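\documentclass[a4paper,11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm,fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\thit}{t_{\mathrm{hit}}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\trel}{t_{\mathrm{rel}}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Inf}{\operatorname{Inf}}

\begin{document}

\title{Sharp thresholds for increasing properties\\ of the trace of a random walk}
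\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A property of the trace of a Markov chain is increasing if further visits cannot destroy it, the basic example being that the state space has been covered. We say that it has a sharp threshold if the time at which it is acquired fluctuates much less than the larger of its mean and the maximal hitting time. For lazy random walks on vertex-transitive graphs, we prove that all symmetric increasing properties have sharp thresholds if and only if the relaxation time is of smaller order than the maximal hitting time. More generally, for any chain whose mixing time is of smaller order than its maximal hitting time, a threshold fails to be sharp exactly when some single vertex has a macroscopic influence. These are analogues of theorems of Friedgut--Kalai and Russo for product measures, and we also give a version for random interlacements. Applications concern the fragmentation of a transitive graph by a random walk, and the $\lambda$-biased walk on a binary tree.
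\end{abstract}

\section{Introduction}

When is the time that a random walk needs to complete a task asymptotically deterministic? If the task is to visit every vertex, the answer is due to Aldous \cite{Ald91}: the cover time concentrates when its mean is much larger than the maximal hitting time, and otherwise it fails to do so from some starting point. (See \cite{Her} for a spectral version.) The $\lambda$-biased walk on a binary tree displays both behaviours. Its cover time concentrates for $\lambda\geq1$ \cite{Bai,CLS}, whereas Croydon \cite{Cr} showed that for $\lambda<1$ it has a random scaling limit. In the concentrated case the first order is given by the Gaussian free field \cite{DLP,Zhai}, and limit laws for the fluctuations are now available even in two dimensions \cite{DRZ,Zhou}. Covering is only one task, however. Many others, such as breaking the unvisited set into small components, are completed on the time scale of the maximal hitting time itself, and there a comparison of the two scales decides nothing. In this article we give a criterion that applies to all monotone tasks.

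To state it, we need some notation. Let $P$ be an irreducible, aperiodic transition matrix on a finite set $V$ with $|V|\geq2$, and let $\pi$ be its stationary distribution. Under $\PP$, let $(X_t)_{t\in\ZZ}$ be the stationary chain, and set $\PP_y:=\PP(\cdot\mid X_0=y)$. We write $H_y:=\min\{t\geq0:X_t=y\}$ and $\thit:=\max_{x,y}\EE_xH_y$. We also write $\tmix$ for the total variation mixing time at level $1/4$ and, when $P$ is reversible, $\trel$ for the inverse of the spectral gap. For an interval $I\subseteq\ZZ$, define the vector of visit counts
\[L_I(y):=|\{t\in I:\:X_t=y\}|,\qquad y\in V,\]
and put $L_t:=L_{[0,t)}$. An \emph{increasing property} is a non-empty set $\cA\subseteq\ZZ_+^V$ such that $a\in\cA$ and $b\geq a$ imply $b\in\cA$. This includes every increasing property of the range, and so every decreasing property of the vacant set $\{y:L_t(y)=0\}$. The property is acquired at time
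\[\tau:=\min\{t\geq0:\:L_t\in\cA\}.\]
Given a sequence of chains and properties (whose index we suppress), we say that the \emph{threshold is sharp} if
\begin{equation}\label{sharp}
\max_{y\in V}\left\|\tau-\EE\tau\right\|_{L^2(\PP_y)}=o\left(\thit+\EE\tau\right).
\end{equation}
Provided that $\EE\tau$ is at least of order $\thit$, this says that $\tau/\EE\tau\to1$ from every starting point.

For a set of vertices sampled from a product measure, the corresponding question has a classical answer. Russo's approximate zero-one law \cite{Russo} states that an increasing event has a sharp threshold unless some coordinate has a macroscopic influence on it. Quantitative forms were found in \cite{KKL,Tal}, and Friedgut and Kalai \cite{FK} deduced that every increasing event with a transitive symmetry group has a sharp threshold. These results extend to measures satisfying the FKG lattice condition \cite{GG}, but that extension does not cover the range of a random walk. The range is connected, so that sites cannot be inserted or deleted one at a time, and it typically has long-range correlations. As far as we know, no general theorem of this type has been available for it. Our first result provides one, under a condition that is also necessary.

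\begin{theorem}\label{main1}
Consider the lazy simple random walks on a sequence of finite, connected, vertex-transitive graphs with $|V|\to\infty$. The following are equivalent.\\
(a) Every sequence of increasing properties, each invariant under some transitive group of automorphisms, has a sharp threshold.\\
(b) $\trel=o(\thit)$.
\end{theorem}

Since $\thit\geq|V|-1$, condition (b) holds whenever $\trel=o(|V|)$. It thus holds for hypercubes, transitive expanders and tori of dimension at least three. It also holds for two-dimensional tori, and it fails for cycles.

Symmetry is used only to show that no vertex is influential, in the following sense. Let the trace grow in both directions of time, by setting
\[L^\circ_t:=L_{[-\lfloor t/2\rfloor,\lceil t/2\rceil)},\qquad \tau^\circ:=\min\{t\geq0:\:L_t^\circ\in\cA\}.\]
Under $\PP$, the times $\tau^\circ$ and $\tau$ have the same law. The quantity
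\[\Delta:=\max_{y\in V}\left(\EE\tau^\circ-\EE_y\tau^\circ\right)\geq 0\]
is the most time that can be saved by forcing the path through one chosen vertex. The next result does not assume reversibility.

\begin{theorem}\label{main2}
Consider a sequence of chains with $\tmix=o(\thit)$.\\
(a) A sequence of increasing properties has a sharp threshold if and only if $\Delta=o(\thit+\EE\tau)$.\\
(b) Suppose that $P$ and $\cA$ are invariant under a group $\Gamma$ of permutations of $V$, and let $\thit^\Gamma$ be the maximal hitting time of the chain induced on the orbits of $\Gamma$. If $\thit^\Gamma=o(\thit)$, then the threshold is sharp.
\end{theorem}

The same argument applies to random interlacements on a transient, locally finite weighted graph \cite{Szn,Tei}. Write $\bP_u$ for their law at level $u$, $\ell(y)$ for the total number of visits to $y$, and $\mathrm{cap}(y)$ for the capacity of $\{y\}$.

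\begin{theorem}\label{main3}
For all $\kappa,K,\varepsilon>0$ there exists $\delta>0$, not depending on the graph, for which the following holds. Let $A$ be an event that is an increasing function of $(\ell(y))_{y\in\Lambda}$, with $\Lambda$ finite. If $\bP_u(A)\in[\varepsilon,1-\varepsilon]$, and
\[u\,\mathrm{cap}(y)\geq\kappa,\qquad \Cov_u\left(\one_A,\ell(y)\right)\leq\delta\,\bE_u\ell(y),\qquad\forall y\in\Lambda,\]
then $u\frac{d}{du}\bP_u(A)>K$.
\end{theorem}

As an illustration, consider the disappearance of large components from the vacant set. This has been studied on tori \cite{BS,TW} and on random regular graphs \cite{CTW}, and on tori the sharpness of the transition was established in \cite{DGRST}. Those works rest on a comparison with a model on a specific infinite graph, and they give finer information than the following statement, such as the location of the transition. On the other hand, the statement needs no knowledge of the local geometry.

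\begin{cor}\label{frag}
Assume the setting of Theorem \ref{main1}, with $\trel=o(\thit)$, and fix $\alpha\in(0,1)$. Let $\tau$ be the first time at which every connected component of the vacant set has fewer than $\alpha|V|$ vertices. Then $(\tau-\EE\tau)/\thit\to0$ in $L^2$.
\end{cor}

\begin{rem}
(a) The term $\thit$ cannot be removed from \eqref{sharp}. Take the complete graph on $\ZZ/kn\ZZ$, with $k\geq2$ fixed, and the property that the range contains a coset of the subgroup of order $k$. As in the birthday problem, $\tau/n^{1-1/k}$ has a non-degenerate limit, while $\thit$ is of order $n$.\\
(b) Our results are qualitative, like Russo's, and the proof gives no useful rate in \eqref{sharp}. By analogy with \cite{Tal}, one might expect the ratio of $\Var\tau$ to $\thit(\thit+\EE\tau)$ to be at most of order $1/\log(\thit/\trel)$ in the setting of Theorem \ref{main1}. We do not prove this.
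\end{rem}

Let us describe the proof and its sources. When $\EE\tau\gg\thit$, concentration follows from a martingale estimate in the spirit of \cite{Ald91,Ald16}, so the real issue is the case when $\EE\tau$ is of order $\thit$. There, we first replace the walk by a Poisson process of short killed paths, a finite version of the finitary interlacements of \cite{Bow}. This is done by gluing paths at an intersection point, using a second moment calculation of the kind found in \cite{PSSS}. By a theorem of Bourgain (see the appendix of \cite{Fri}), a threshold that is not sharp then forces the presence of \emph{boosters}, meaning bounded collections of paths whose addition raises the probability of $\cA$ by a constant. The main new step is to rule these out. A path builds up its boost gradually, and if it is interrupted at any vertex, then one of the other paths through that vertex can finish the job. We use this to show that, for every small $r$, boosters force the existence of a set of weaker boosters, with boost exceeding $r$, whose measure is at least of order $1/(r\log(1/r))$. This function is not integrable at zero, which contradicts a bound on the total influence. The stopping argument involved resembles that behind the reverse $L\log L$ maximal inequality for martingales \cite{Gun}.

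Finally, we return to the binary tree of depth $n$, with the edges between levels $i$ and $i+1$ given conductance $\lambda^{-i}$. The orbits of its automorphism group $\Gamma$ are the levels, and the orders of the two hitting times in Theorem \ref{main2}(b) are as follows.

\begin{center}
\begin{tabular}{|c|c|c|}
Regime & $\thit$ & $\thit^\Gamma$\\
\hline
$\lambda<1$ & $(2/\lambda)^n$ & $(2/\lambda)^n$\\
$\lambda=1$ & $n2^n$ & $2^n$\\
$\lambda\in(1,2)$ & $2^n$ & $(2/\lambda)^n$\\
$\lambda=2$ & $n2^n$ & $n^2$\\
$\lambda>2$ & $\lambda^n$ & $(\lambda/2)^n$
\end{tabular}
\end{center}

\noindent
The transition at $\lambda=1$ observed for the cover time in \cite{Cr} is therefore an instance of a more general one.

\begin{cor}\label{tree}
For the lazy $\lambda$-biased walk on the binary tree, all sequences of automorphism-invariant increasing properties have sharp thresholds if and only if $\lambda\geq1$.
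\end{cor}

Section \ref{sec2} collects the estimates that we need for a single chain. Section \ref{sec3}, which is the core of the article, proves an approximate zero-one law for Poisson processes of killed paths. The results above are deduced in Section \ref{sec4}, and Appendix \ref{appa} states the facts about Poisson functionals that we quote. We abbreviate $h:=\thit$ and $m:=\tmix$, and non-integer times are to be rounded down.

\section{The underlying chain}\label{sec2}

In this section the chain is fixed. Let $p_r(x,y):=P^r(x,y)/\pi(y)$, and let $d(r)$ be the worst-case total variation distance from $\pi$ at time $r$, so that $d(r)\leq2^{-\lfloor r/m\rfloor}$ (see \cite[Chapter 4]{LPW}). For $s\geq1$, set
\[Z_s(x,y):=\sum_{r=0}^{s-1}\left(p_r(x,y)-1\right),\qquad C_s(x,y):=\Cov_\PP\left(\frac{L_s(x)}{s\pi(x)},\frac{L_s(y)}{s\pi(y)}\right).\]
We begin with some standard bounds.

\begin{lem}\label{basic}
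(a) $|Z_s(x,y)|\leq h$ and $\sum_y\pi(y)|Z_s(x,y)|\leq4m$.\\
(b) $|C_s(x,y)|\leq3h/s$ and $\sum_{x,y}\pi(x)\pi(y)C_s(x,y)^2\leq36mh/s^2$.\\
(c) If $P$ is lazy and reversible, then $m\leq\lceil(2\trel h)^{1/2}\rceil$. Moreover, if $\varphi$ is an eigenfunction for the eigenvalue $1-1/\trel$, and $B:=\{\varphi>0\}$, then there is an $x$ such that
\[\PP_x\left(X_0,\dots,X_t\in B\right)\geq(1-1/\trel)^t,\qquad\forall t\geq0.\]
\end{lem}
\begin{proof}
(a) The function $g(x):=\EE_xH_y$ satisfies $(I-P)g=1-\one_y/\pi(y)$. Hence $Z_s(\cdot,y)=P^sg-g$, which gives the first bound. The second sum is at most $2\sum_rd(r)\leq4m$.\\
(b) Splitting the pairs of times according to their order gives
\[s^2C_s(x,y)=\sum_{r=1}^s\left(Z_r(x,y)+Z_r(y,x)-Z_1(y,x)\right).\]
By (a), $|C_s|$ is at most $3h/s$, and its average with respect to $\pi\otimes\pi$ is at most $12m/s$.\\
(c) Let $1-\gamma_i\in[0,1)$ be the non-trivial eigenvalues, with orthonormal eigenfunctions $\varphi_i$. Letting $s\to\infty$ in (a) gives $\sum_i\varphi_i(y)^2/\gamma_i\leq h$. Since $(1-\gamma_i)^s\leq(\gamma_is)^{-2}\leq\trel/(\gamma_is^2)$, the Cauchy--Schwarz inequality yields $|p_s(x,y)-1|\leq\trel h/s^2$, and the bound on $m$ follows. For the last claim, note that $P(\varphi\one_B)\geq(1-1/\trel)\varphi$ on $B$. Iterate this, and take $x$ to be a maximiser of $\varphi$.
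\end{proof}

Taking $s=1$ in (a) shows that $h\geq1/\min_y\pi(y)-1\geq|V|-1$. The next lemma settles the case $\EE\tau\gg h$, and also supplies uniform integrability. Here and below, we write
\[\bar h:=h+\EE\tau.\]

\begin{lem}\label{var}
For any increasing property and all $x,y\in V$, we have $|\EE_x\tau-\EE_y\tau|\leq h$ and
\begin{equation}\label{tail}
\PP_x\left(\tau>j\lceil2\bar h\rceil\right)\leq2^{-j},\qquad\forall j\geq0.
\end{equation}
Moreover, $\Var_{\PP_x}\tau\leq80h(h+\EE_x\tau)$.
\end{lem}
\begin{proof}
Let $\phi(a,x):=\EE_x\min\{t:a+L_t\in\cA\}$, which is finite and non-increasing in $a$. By waiting for the chain to reach $y$, we see that $\phi(a,x)\leq h+\phi(a,y)$. This gives the first claim, and so $\EE_x\tau\leq\bar h$. The bound \eqref{tail} follows from Markov's inequality, the Markov property and monotonicity.

Now consider the martingale
\[M_t:=\EE_x(\tau\mid X_0,\dots,X_t)=t\wedge\tau+\phi(L_t,X_t).\]
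Since $L_{t+1}$ is determined at time $t$, and $\phi(L_{t+1},\cdot)$ has oscillation at most $h$, we have $|M_{t+1}-M_t|\leq h$. Since $L$ increases, we also have $M_t-M_s\leq h+t-s$ for $s\leq t$. Fix a block $[t_0,t_1]$ of length $\lceil h\rceil$, condition on the past at $t_0$, and set $D:=M_{t_1}-M_{t_0}$. For any stopping time $\sigma$ in the block, $M_{t_1}-M_\sigma$ is at most $3h$ and has conditional mean zero. Its negative part thus has conditional mean at most $3h$. For $r\geq3h$, let $\sigma$ be the first time in the block at which $M-M_{t_0}<-r$. If there is such a time, then $M_\sigma-M_{t_0}\geq-r-h$ and $D_->r-3h$. Consequently
\[\EE_x(D_--r-h)_+\leq3h\,\PP_x(D_->r-3h).\]
Integrating over $r\geq3h$ gives $\frac12\EE_x(D_--4h)_+^2\leq3h\,\EE_xD_-\leq9h^2$, and hence $\EE_xD^2\leq80h^2$. Finally, $D=0$ if $t_0\geq\tau$, and at most $1+\tau/h$ consecutive blocks start before $\tau$. Summing the orthogonal increments completes the proof.
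\end{proof}

We next bound the effect of conditioning on $X_0=y$. The group in the statement may be trivial, in which case $\thit^\Gamma=h$.

\begin{lem}\label{cond}
Suppose that $P$ and $\cA$ are invariant under $\Gamma$. Let $I$ be an interval of $t$ integers, let $s\geq1$, and set $q:=\PP(\tau\leq t+s)$. Then, for every $y\in V$,
\[\PP_y(L_I\in\cA)\leq q+\left(3q\,\thit^\Gamma/s\right)^{1/2}.\]
\end{lem}
\begin{proof}
Let $O$ be the orbit of $y$, and $N:=(s\pi(O))^{-1}\sum_{r=0}^{s-1}\one_{\{X_r\in O\}}$. By stationarity and invariance, $\PP(L_{I+r}\in\cA\mid X_r\in O)=\PP_y(L_I\in\cA)$. All the intervals $I+r$ with $0\leq r<s$ lie in a single interval $J$ of $t+s$ integers, and so
\[\PP_y(L_I\in\cA)\leq\EE\left(N\one_{\{L_J\in\cA\}}\right)\leq q+\left(q\Var N\right)^{1/2}.\]
Lemma \ref{basic}(b), applied to the chain on orbits, gives $\Var N\leq3\thit^\Gamma/s$.
\end{proof}

It is clear that a long path contains two nearly independent shorter ones. The last lemma of the section gives the converse, namely that two independent paths contain a single one of nearly their total length.

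\begin{lem}\label{glue}
Let $L'$ be the visit counts of an independent stationary copy $X'$ of $X$. For any increasing $F:\ZZ_+^V\to[0,1]$ and integers $a,b\geq0$, $s\geq1$,
\[\EE F\left(L_{(a+b-2s)_+}\right)\leq\EE F\left(L_a+L'_b\right)+6(mh)^{1/2}/s.\]
\end{lem}
\begin{proof}
The claim is trivial unless $a,b\geq s$. For $a-s\leq i<a$ and $0\leq j<s$, the variable $W_{ij}:=\one_{\{X_i=X'_j\}}/\pi(X_i)$ is a probability density. Under the law that it defines, the path
\[X_0,\dots,X_i,X'_{j+1},\dots,X'_{b-1}\]
is a stationary chain. This path has more than $a+b-2s$ terms, and its visit counts are at most $L_a+L'_b$. So, if $W$ is the average of the $s^2$ variables $W_{ij}$, then
\[\EE F\left(L_{a+b-2s}\right)\leq\EE\left(WF(L_a+L'_b)\right)\leq\EE F(L_a+L'_b)+(\Var W)^{1/2}.\]
By the independence of $X$ and $X'$,
\[\EE W^2=\sum_{x,y}\pi(x)\pi(y)\left(1+C_s(x,y)\right)^2=1+\sum_{x,y}\pi(x)\pi(y)C_s(x,y)^2,\]
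where we used that $\sum_y\pi(y)C_s(x,y)=0$. Lemma \ref{basic}(b) now gives the result.
\end{proof}

\section{Poisson processes of killed paths}\label{sec3}

Let $Q$ be a substochastic matrix on a finite set $V$ with $Q^n\to0$, and let $\mu$ be a finite measure on $V$. Running the killed chain $Q$ from the initial measure $\mu$ defines a finite measure $\nu$ on the countable set $\cW$ of finite paths. Under $\bP$, let $\omega$ be a Poisson process on $\cW$ with intensity $\nu$. For a path or a finite collection of paths $S$, we write $\ell_S\in\ZZ_+^V$ for its total visit counts. Collections are always counted with multiplicity.

Fix an increasing property $\cA$, and put $f:=\one_\cA$. To lighten the notation, we write $S$ in place of $\ell_S$ when it appears as the argument of a function on $\ZZ_+^V$. The \emph{boost} of $a\in\ZZ_+^V$ is
\[\beta(a):=\bE f(\omega+a)-\bE f(\omega).\]
A path $w\in\omega$ is \emph{pivotal} if $f(\omega)=1$ and $f(\omega-w)=0$. By the Mecke formula \eqref{mecke}, the expected number of pivotal paths is the \emph{total influence}
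\[\mathrm{I}:=\int\beta(w)\,\nu(dw).\]
For $y\in V$, let $\kappa_y:=\nu(\{w:\ell_w(y)>0\})$, which we assume is positive. The \emph{influence} of $y$ is
\begin{equation}\label{inf}
\Inf_y:=\frac{\Cov(f(\omega),\ell_\omega(y))}{\bE\ell_\omega(y)}=\frac{\int\beta(w)\ell_w(y)\,\nu(dw)}{\int\ell_w(y)\,\nu(dw)},
\end{equation}
where the equality is again due to \eqref{mecke}. The goal of this section is the following result.

\begin{theorem}\label{core}
For all $\kappa,K,\varepsilon>0$ there exists $\delta>0$ such that, if $\mathrm{I}\leq K$, and $\kappa_y\geq\kappa$ and $\Inf_y\leq\delta$ for every $y\in V$, then $\Var f(\omega)\leq\varepsilon$.
\end{theorem}

For the rest of the section, we assume that the hypotheses of the theorem hold for some $\delta$. It will be necessary to discard configurations with many pivotal paths. To do so, for $j\in\ZZ_+\cup\{\infty\}$, let $g_j(\omega,a)$ be the indicator of the event that
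\[f(\omega)=0,\qquad f(\omega+a)=1,\qquad\left|\{w\in\omega:\:f(\omega-w+a)=0\}\right|\leq j,\]
and define the \emph{truncated boost} $\beta_j(a):=\bE g_j(\omega,a)$. Because $f$ is increasing, $\beta_j(a)$ is non-decreasing in both $a$ and $j$. Clearly $\beta_\infty=\beta$. We also introduce
\[\Psi(r):=\left(2+\kappa^{-1}\right)r\log(e/r),\qquad r\in(0,1],\]
with $\Psi(0):=0$. This function is increasing and satisfies $\Psi(r)\geq r$.

Our first lemma says that a path started from any one vertex cannot amplify a boost by much. The reason is that $\omega$ has a reasonable chance of containing such a path already.

\begin{lem}\label{harnack}
Let $\gamma$ be the killed chain started from $y\in V$. For every $a\in\ZZ_+^V$ and $j\in\ZZ_+\cup\{\infty\}$,
\[\bE\beta_j(a+\gamma)\leq\Psi\left(\beta_{j+1}(a)\right)+\delta.\]
\end{lem}
\begin{proof}
Let $w$ be independent of $\omega$, with law $\nu$ conditioned on visiting $y$. From its first visit to $y$ onwards, $w$ is distributed as $\gamma$. It therefore suffices to bound $\bE\beta_j(a+w)$. Considering the two possible values of $f(\omega+w)$, we find that
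\begin{equation}\label{split}
g_j(\omega,a+w)\leq\left(f(\omega+w)-f(\omega)\right)+g_{j+1}(\omega+w,a).
\end{equation}

The path $w$ consists of an initial part ending at $y$, a geometric number of i.i.d.\ loops at $y$, and a final part, all independent. Biasing its law by $\ell_w(y)$ only makes the number of loops stochastically larger. By \eqref{inf}, the first term on the right of \eqref{split} thus has mean at most $\Inf_y\leq\delta$.

For the second term, let $N$ be the number of paths of $\omega$ that visit $y$, which is Poisson with mean $\kappa_y$. Let $E:=\{g_{j+1}(\omega,a)=1\}$ and $b:=\bP(E)=\beta_{j+1}(a)$. By \eqref{mecke}, the second term has mean $\bE(N\one_E)/\kappa_y$. If $b=0$, this vanishes. Otherwise, Jensen's inequality gives
\[\bE(N\mid E)\leq\log\left(b^{-1}\bE e^N\right)=(e-1)\kappa_y+\log(1/b),\]
and so the mean is at most $\Psi(b)$.
\end{proof}

Now fix $k\geq1$. For $\theta>0$, let $\cM_\theta$ be the set of $k$-tuples $\bw=(w_1,\dots,w_k)$ such that the removal of any one entry leaves a collection with boost at most $\theta$. The truncated boost is integrable over such tuples, in the following sense.

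\begin{lem}\label{mass}
For every finite $j$,
\[\int_{\cM_\theta}\left(\beta_j(\bw)-k\theta\right)_+\nu^k(d\bw)\leq(j+k)^k.\]
\end{lem}
\begin{proof}
Let $\varrho(\bw)$ be the probability that the configuration $\omega+\bw$ has at most $j+k$ pivotal paths, and that $w_1,\dots,w_k$ are among them. Suppose that $g_j(\omega,\bw)=1$ but this event fails. Then $f(\omega)=0$ and $f(\omega+\bw-w_i)=1$ for some $i$. Hence $\varrho\geq\beta_j-k\theta$ on $\cM_\theta$. By \eqref{mecke}, the integral $\int\varrho\,d\nu^k$ is the expected number of ordered $k$-tuples of distinct pivotal paths of $\omega$, counted only when there are at most $j+k$ pivotal paths. This is at most $(j+k)^k$.
\end{proof}

We come to the key estimate, which combines the two preceding lemmas by stopping the last path of a tuple when its boost crosses a given level.

\begin{lem}\label{levels}
Let $j$ be finite and $\theta,r_0\in(0,1]$, and set $\theta':=2k(\Psi(\theta)+\delta)$. If $k\theta'<r_0$, then
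\[\nu^k\left(\cM_\theta\cap\{\beta_j>r_0\}\right)\int_{k\theta'}^{r_0}\frac{dr}{\Psi(r)}\leq\frac{4(j+k+1)^k}{r_0}.\]
\end{lem}
\begin{proof}
Fix $r\in[k\theta',r_0]$, and note that $r\geq\max\{\theta,\delta\}$. Given $\bw$, write $w_k=(x_0,x_1,\dots)$, and let $w_k^{<i}:=(x_0,\dots,x_{i-1})$, which is empty for $i=0$. Put $S:=w_1+\dots+w_{k-1}$. Define $\sigma$ to be the first index $i$ of the path $w_k$ for which
\[\beta_{j+1}\left(S+w_k^{<i+1}\right)>r,\]
with $\sigma=\infty$ if there is none. For fixed $w_1,\dots,w_{k-1}$, this is a stopping time. The event
\[F_r:=\left\{\sigma<\infty,\ \left(w_1,\dots,w_{k-1},w_k^{<\sigma}\right)\in\cM_\theta\right\}\]
is determined at time $\sigma$. By the strong Markov property, given $w_1,\dots,w_{k-1}$ and the path up to this time, $w_k$ is the concatenation of $w_k^{<\sigma}$ with a killed chain $\gamma$ started from $x_\sigma$. We make three observations about $F_r$.

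Firstly, by monotonicity, $F_r$ contains $\cM_\theta\cap\{\beta_j>r_0\}$. So
\begin{equation}\label{o1}
r_0\,\nu^k\left(\cM_\theta\cap\{\beta_j>r_0\}\right)\leq\int_{F_r}\beta_j\,d\nu^k.
\end{equation}

Secondly, on $F_r$ we have $\beta_{j+1}(S+w_k^{<\sigma})\leq r$. Indeed, this holds by the definition of $\sigma$ if $\sigma\geq1$, and because $\beta(S)\leq\theta\leq r$ if $\sigma=0$. Averaging over $\gamma$ and applying Lemma \ref{harnack}, we obtain
\begin{equation}\label{o2}
\int_{F_r}\beta_j\,d\nu^k\leq\left(\Psi(r)+\delta\right)\nu^k(F_r)\leq2\Psi(r)\,\nu^k(F_r).
\end{equation}

Thirdly, on $F_r$ we have $\beta(S-w_i+w_k^{<\sigma})\leq\theta$ for each $i<k$. By Lemma \ref{harnack} with $j=\infty$ and Markov's inequality, the conditional probability that $\beta(\bw-w_i)>\theta'$ is at most $1/(2k)$. Since also $\beta(S)\leq\theta\leq\theta'$, the tuple $\bw$ lies in $\cM_{\theta'}$ with conditional probability at least $1/2$. Moreover, $\beta_{j+1}(\bw)>r$ on $F_r$. Hence
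\begin{equation}\label{o3}
\nu^k(F_r)\leq2\nu^k\left(\cM_{\theta'}\cap\{\beta_{j+1}>r\}\right).
\end{equation}

From \eqref{o1}, \eqref{o2} and \eqref{o3},
\[\frac{r_0}{4\Psi(r)}\,\nu^k\left(\cM_\theta\cap\{\beta_j>r_0\}\right)\leq\nu^k\left(\cM_{\theta'}\cap\{\beta_{j+1}>r\}\right).\]
Integrate over $r\in[k\theta',r_0]$. The integral of the right-hand side is at most $\int_{\cM_{\theta'}}(\beta_{j+1}-k\theta')_+d\nu^k$, which Lemma \ref{mass} bounds by $(j+k+1)^k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{core}]
Consider any sequence of models that satisfy the hypotheses with $\kappa$ and $K$ fixed and $\delta\to0$. We must show that $\Var f(\omega)\to0$. Let $q_k(r)$ be the probability that $\omega$ contains a collection of at most $k$ paths whose boost exceeds $r$. By Lemma \ref{poissonbourgain}, it is enough to prove that
\begin{equation}\label{claim}
q_k(r)\to0,\qquad\forall k\geq0,\ r>0.
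\end{equation}
We use induction on $k$, the case $k=0$ being trivial. If \eqref{claim} holds for $k-1$, then we can choose $\theta\to0$ so slowly that $q_{k-1}(\theta)\to0$.

Fix $r\in(0,1)$ and a finite $j\geq1$. Let $E_j$ be the event that there are more than $j$ pivotal paths, so that $\bP(E_j)\leq K/j$. Once $\theta<2r$, a configuration contributing to $q_k(2r)$ must do one of three things.
\begin{itemize}
\item It contains at most $k-1$ paths whose boost exceeds $\theta$.
\item It contains a $k$-tuple $\bw$ with $\beta(\bw)-\beta_j(\bw)>r$.
\item It contains a $k$-tuple in $\cM_\theta\cap\{\beta_j>r\}$.
\end{itemize}
In the second case, $\bP(\omega'+\bw\in E_j)>r$, where $\omega'$ is an independent copy of $\omega$. We can thus bound the probability of that case by Lemma \ref{rare}, and that of the third by \eqref{mecke}. This gives
\[q_k(2r)\leq q_{k-1}(\theta)+\frac{4^kK}{r^2j}+\nu^k\left(\cM_\theta\cap\{\beta_j>r\}\right).\]
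Now $\theta'=2k(\Psi(\theta)+\delta)\to0$, and $\int_0^r ds/\Psi(s)=\infty$. So the last term tends to zero by Lemma \ref{levels}. Letting $j\to\infty$ afterwards establishes \eqref{claim}.
\end{proof}

\section{Proofs of main results}\label{sec4}

We return to the setting of the introduction, and consider a sequence of chains with $m=o(h)$. In particular, $h\to\infty$. Set
\[\rho:=(m/h)^{1/8},\qquad T:=\lceil\rho h\rceil,\qquad s:=\lceil\rho^2h\rceil.\]
For $u>0$, let $\omega_u$ be the Poisson process of Section \ref{sec3} with
\[Q=(1-1/T)P,\qquad\mu=(uh/T)\pi.\]
Its paths are stationary chains whose lengths are geometric on $\{1,2,\dots\}$ with mean $T$. Let $w^y$ be independent of $\omega_u$, with the law of the path $(X_t)_{-\zeta^-<t<\zeta^+}$ under $\PP_y$, where $\zeta^\pm$ are two further independent geometric variables with mean $T$.

\begin{lem}\label{killed}
For the process $\omega_u$, we have $\kappa_y\geq uh/(T+h)$ and
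\[\Inf_y=\bP(\omega_u+w^y\in\cA)-\bP(\omega_u\in\cA).\]
\end{lem}
\begin{proof}
The mean number of visits of $\omega_u$ to $y$ is $uh\pi(y)$. It is also equal to $\kappa_y$ times the mean number of visits to $y$ of the killed chain started from $y$. By Lemma \ref{basic}(a), the latter is $\pi(y)\bE(\zeta^++Z_{\zeta^+}(y,y))\leq\pi(y)(T+h)$. This proves the first claim. Next, weighting $\nu$ by $\ell_w(y)$ amounts to marking a visit to $y$, and the numbers of steps before and after the mark are then independent geometric variables. So the normalised weighted measure is the law of $w^y$, and \eqref{inf} gives the second claim.
\end{proof}

The following lemma shows that the walk and the Poisson process can be interchanged, at the cost of an arbitrarily small change in $u$.

\begin{lem}\label{compare}
Fix $u,\eta>0$. Uniformly in increasing $F:\ZZ_+^V\to[0,1]$ and $y\in V$:\\
(a) $\bE F(\omega_u)\leq\EE F(L_{(u+\eta)h})+o(1)$;\\
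(b) $\EE F(L_{uh})\leq\bE F(\omega_{u+\eta})+o(1)$;\\
(c) $\bE F(\omega_u+w^y)\leq\EE_yF(L^\circ_{(u+\eta)h})+o(1)$.
\end{lem}
\begin{proof}
Let $N$ be the number of paths in $\omega_u$, and $\Sigma$ their total length. Then $\bE N\leq u/\rho$, $\bE\Sigma=uh$ and $\Var\Sigma\leq2uhT=o(h^2)$. Hence $Ns/h\to0$ and $\Sigma/h\to u$ in probability. Note also that $d(s)\leq2^{-\lfloor\rho^{-6}\rfloor}$ and $(mh)^{1/2}/s\leq\rho^2$. In the proofs of (a) and (b), we condition on the number of paths and on their lengths.

(a) Cut consecutive segments of the given lengths from $X$, leaving gaps of $s$ steps between them. Up to an error of $Nd(s)$ in total variation, the segments are independent stationary chains. With probability tending to one, they all lie in $[0,(u+\eta)h)$.

(b) Apply Lemma \ref{glue} repeatedly to the paths of $\omega_{u+\eta}$, each time to the increasing function obtained from $F$ by averaging over the paths not involved. With $N$ and $\Sigma$ now referring to $\omega_{u+\eta}$, this shows that the conditional mean of $F(\omega_{u+\eta})$ is at least
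\[\EE F\left(L_{(\Sigma-2Ns)_+}\right)-6N\rho^2.\]
The last term has mean $O(\rho)$, and $\Sigma-2Ns\geq uh$ with probability tending to one.

(c) Realise $w^y$ as a segment of $X$ under $\PP_y$, and condition on it. The parts of $X$ before and after this segment are then independent. The part starting $s$ steps after its end is within $d(s)$ of a stationary chain in total variation. For the other side, let $z$ be the first vertex of $w^y$, and go back from it by an independent number of steps that is uniform on $\{s,\dots,2s-1\}$. With respect to a stationary chain, the part of $X$ ending at this time has density
\[\frac1s\sum_{r=s}^{2s-1}p_r(x,z)=1+\frac1s\sum_{x'}\left(P^s(x,x')-\pi(x')\right)Z_s(x',z),\]
where $x$ is its last vertex. By Lemma \ref{basic}(a), this differs from $1$ by at most $2d(s)h/s\to0$. Furthermore, $(\zeta^\pm+2s)/h\to0$ in probability. So, up to an error $o(1)$, the counts $L^\circ_{(u+\eta)h}$ dominate the sum of those of $w^y$ and of two independent stationary chains of length $(u/2+\eta/4)h$. Applying (a) to each of the two chains, with $u/2$ in place of $u$, gives the result.
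\end{proof}

We can now transfer Theorem \ref{core} to the stationary walk.

\begin{prop}\label{stat}
If $m=o(h)$ and $\Delta=o(\bar h)$, then $(\tau-\EE\tau)/\bar h\to0$ in probability under $\PP$.
\end{prop}
\begin{proof}
We may pass to subsequences. If $\EE\tau/h\to\infty$, the claim follows from Lemma \ref{var}. So assume that $\bar h=O(h)$, and that $\tau/h$ converges in law under $\PP$, with limiting distribution function $G$. By \eqref{tail}, the means converge too, and it remains to show that $G$ takes only the values $0$ and $1$. We display the index of the sequence where this is helpful, and set
\[G_n(u):=\bP(\omega_u\in\cA).\]
By Lemma \ref{compare}(a) and (b), $G_n\to G$ at the continuity points of $G$ in $(0,\infty)$.

We first check that, for any choice of vertices $y_n$, the law of $\tau^\circ/h$ under $\PP_{y_n}$ also converges to $G$. Since $\tau^\circ\leq2\tau$, these laws are uniformly integrable by \eqref{tail}. If $\tilde G$ is a subsequential limit, then $\tilde G\geq G$ by Lemma \ref{compare}(c). On the other hand, $\EE_{y_n}\tau^\circ\geq\EE\tau-o(h)$ by assumption, so the mean of $\tilde G$ is at least that of $G$. Hence $\tilde G=G$.

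Suppose for a contradiction that $0<G<1$ on some open interval in $(0,\infty)$, and choose a point $u_*$ in this interval at which $G$ is differentiable. For all small $\eta>0$ such that $G$ is continuous at $u_*+\eta$, we have
\[\lim_{n\to\infty}\frac{G_n(u_*+\eta)-G_n(u_*)}{\eta}<G'(u_*)+1.\]
By the mean value theorem and a diagonal argument, there exist $u_n\to u_*$ with $G_n'(u_n)\leq G'(u_*)+1$ for large $n$. We now verify the hypotheses of Theorem \ref{core} for $\omega_{u_n}$. Its total influence is $u_nG_n'(u_n)$ (see Appendix \ref{appa}), which is bounded. By Lemma \ref{killed}, $\kappa_y\geq u_*/2$ for all $y$ when $n$ is large. Finally, by monotonicity and the continuity of $G$ at $u_*$, we have $G_n(u_n)\to G(u_*)$. So Lemmas \ref{killed} and \ref{compare}(c), together with the previous paragraph, give
\[\limsup_{n\to\infty}\max_{y}\Inf_y\leq G(u_*+\eta)-G(u_*)\]
for every $\eta>0$, and thus $\max_y\Inf_y\to0$. Theorem \ref{core} yields $G_n(u_n)(1-G_n(u_n))\to0$, which contradicts $0<G(u_*)<1$.
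\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
(a) Suppose first that $(\tau-\EE\tau)/\bar h\to0$ in probability under $\PP$. Fix $\eta>0$, and let $v:=\lceil\eta\bar h\rceil$. Lemma \ref{cond}, applied with the trivial group, $s=v$ and $t=\lfloor\EE\tau\rfloor-2v$, gives
\begin{equation}\label{lower}
\max_y\PP_y\left(\tau\leq\EE\tau-2v\right)\to0,\qquad\max_y\PP_y\left(\tau^\circ\leq\EE\tau-2v\right)\to0.
\end{equation}
(There is nothing to prove if $t<0$.) Ignoring the first $v$ steps of the chain also gives
\begin{equation}\label{upper}
\max_y\PP_y\left(\tau>\EE\tau+2v\right)\leq\PP\left(\tau>\EE\tau+v\right)+d(v)\to0.
\end{equation}

If $\Delta=o(\bar h)$, then the above supposition holds by Proposition \ref{stat}. Since $\eta$ is arbitrary, \eqref{lower}, \eqref{upper} and the tail bound \eqref{tail} imply \eqref{sharp}. Conversely, \eqref{sharp} also implies the supposition. The second part of \eqref{lower} then gives $\Delta\leq(2\eta+o(1))\bar h$ for every $\eta>0$.

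(b) Fix $\eta>0$, and let $v:=\lceil\eta h\rceil$. By Lemma \ref{cond}, uniformly in $t$ and $y$,
\[\PP_y(\tau^\circ>t)\geq\PP(\tau>t+v)-o(1).\]
Summing over $0\leq t<M\bar h$ for a fixed $M$, we obtain
\[\Delta\leq v+\sum_{t\geq M\bar h}\PP(\tau>t)+o(\bar h).\]
By \eqref{tail}, the sum is at most $\eta\bar h$ if $M$ is large enough. So $\Delta=o(\bar h)$, and part (a) applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
If $\trel=o(h)$, then $m=o(h)$ by Lemma \ref{basic}(c). For a transitive group we have $\thit^\Gamma=0$, so (a) follows from Theorem \ref{main2}(b).

Conversely, suppose that $\trel\geq ch$ along a subsequence, where $c>0$. Let $\cA$ be the property that more than half of the vertices have been visited. The expected proportion of vertices not visited before time $t$ is at most $h/t$, and so $\PP_x(\tau>t)\leq2h/t$ for every $x$. By the Markov property, $\EE\tau\leq2\lceil4h\rceil\leq10h$. In Lemma \ref{basic}(c), we can choose the sign of $\varphi$ so that $|B|\leq|V|/2$. As the law of $\tau$ does not depend on the starting point, it follows that $\PP(\tau>t)\geq(1-1/\trel)^t$. Recalling that $h\geq|V|-1\to\infty$, we see that $\PP(\tau>11h)$ is bounded away from zero along the subsequence. Thus the threshold is not sharp.
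\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
By the construction of random interlacements \cite{Szn,Tei}, the trajectories that meet $\Lambda$, followed from their first entrance, form a Poisson process of random walks whose initial measure is $u$ times the equilibrium measure of $\Lambda$. Observed only on $\Lambda$, each of these walks is a killed Markov chain. We are therefore in the setting of Section \ref{sec3}, with $\kappa_y=u\,\mathrm{cap}(y)$ and $\mathrm{I}=u\frac{d}{du}\bP_u(A)$. The result follows from Theorem \ref{core}, with $\varepsilon(1-\varepsilon)/2$ in place of $\varepsilon$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{frag}]
The property is increasing and invariant under all automorphisms. If $\tau>t$, then at least $\alpha|V|$ vertices are not visited before time $t$, so $\PP_x(\tau>t)\leq h/(\alpha t)$ for every $x$. Hence $\EE\tau=O(h)$, and Theorem \ref{main1} applies.
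\end{proof}

\begin{proof}[Proof of Corollary \ref{tree}]
Let $b_n$ be twice the sum of the conductances, and let $o$ be the root. For the lazy walk, the commute time between two vertices is $2b_n$ times their effective resistance. Applying this to the tree, and to the chain on levels, gives
\[b_n\sum_{i=0}^{n-1}\lambda^i\leq h\leq4b_n\sum_{i=0}^{n-1}\lambda^i,\qquad\thit^\Gamma\leq b_n\sum_{i=0}^{n-1}(\lambda/2)^i.\]
So $\thit^\Gamma=o(h)$ if $\lambda\geq1$. In Lemma \ref{basic}(c), we can choose the sign of $\varphi$ so that $o\notin B$. Summing over $t$ then gives $\trel\leq\max_x\EE_xH_o\leq\thit^\Gamma$. Hence $m=o(h)$ for $\lambda\geq 1$, and Theorem \ref{main2}(b) applies.

If $\lambda<1$, then $h=O(b_n)$. Consider the property that the root has been visited, for which $\EE\tau\leq h+1$. Under $\PP_o$ we have $\tau=1$. For a child $x$ of the root, the return time identity $1+\frac12\EE_xH_o=1/\pi(o)=b_n/2$ gives $\EE_x\tau=b_n-1$. So \eqref{sharp} fails.
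\end{proof}

\appendix

\section{Background on Poisson functionals}\label{appa}

Let $\omega$ be a Poisson process with finite intensity $\nu$ on a countable set $\cW$. We use three standard identities, which can be found in \cite[Chapters 4, 18 and 19]{LP}. The first is the Mecke formula: for non-negative $\Phi$,
\begin{equation}\label{mecke}
\bE\sum_{\bw}\Phi(\omega,\bw)=\int\bE\,\Phi(\omega+\bw,\bw)\,\nu^k(d\bw),
\end{equation}
where the sum is over ordered $k$-tuples of distinct points of $\omega$. The second states that, if $F$ is bounded and the intensity is multiplied by $u$, then the derivative of $\bE F(\omega)$ at $u=1$ is $\int\bE(F(\omega+w)-F(\omega))\,\nu(dw)$. For the third, given a collection $S$ of $i$ points, set
\[F_i(S):=\sum_{S'\subseteq S}(-1)^{|S\setminus S'|}\,\bE F(\omega+S').\]
The Fock space isometry then reads
\begin{equation}\label{fock}
\bE F(\omega)^2=\sum_{i\geq0}\frac1{i!}\int F_i^2\,d\nu^i.
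\end{equation}
A consequence is that rare events seldom have boosters.

\begin{lem}\label{rare}
Let $E$ be a set of configurations, and $\omega'$ an independent copy of $\omega$. The probability that $\omega$ contains a collection $S$ of at most $k$ points with $\bP(\omega'+S\in E)>r$ is at most $4^kr^{-2}\bP(\omega\in E)$.
\end{lem}
\begin{proof}
Take $F=\one_E$. By M\"obius inversion, $\bP(\omega'+S\in E)=\sum_{S'\subseteq S}F_{|S'|}(S')$. So any such $S$ has a sub-collection $S'$, possibly empty, with $|F_{|S'|}(S')|>2^{-k}r$. By \eqref{mecke}, Markov's inequality and \eqref{fock}, the expected number of collections $S'\subseteq\omega$ with this property is at most $4^kr^{-2}\bE F(\omega)^2$.
\end{proof}

We also use Bourgain's theorem, in the form given by O'Donnell. Let $x_1,\dots,x_N$ be i.i.d.\ with values in a finite set. For a function $f$ of $x=(x_1,\dots,x_N)$ and $J\subseteq\{1,\dots,N\}$, let
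\[f^{=J}:=\sum_{J'\subseteq J}(-1)^{|J\setminus J'|}\,\bE(f\mid x_{J'})\]
be the components of its orthogonal decomposition, and write $\Var_i$ for the variance in the $i$th coordinate.

\begin{theorem}[{Bourgain; \cite[Theorem 10.47]{OD}}]\label{bourgain}
For all $K,\varepsilon>0$ there exist finite $k$ and $C$ such that the following holds. If $f$ takes values in $\{0,1\}$ and $\sum_i\bE\Var_if\leq K$, then one can assign to each $x$ a family $\mathcal{F}_x$ of at most $C$ sets, each of size at most $k$, with
\[\bE\sum_{J\notin\mathcal{F}_x}f^{=J}(x)^2\leq\varepsilon.\]
\end{theorem}

In the notation of Section \ref{sec3}, this has the following consequence.

\begin{lem}\label{poissonbourgain}
For all $K,\varepsilon>0$ there exist finite $k$ and $C$ such that, if $\mathrm{I}\leq K$, then
\[\Var f(\omega)\leq\varepsilon+C\,\bE\max_{S\subseteq\omega,\,|S|\leq k}\beta(S)^2.\]
\end{lem}
\begin{proof}
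Let $\cW_N$ be finite sets increasing to $\cW$. For large $N$, let $x_1,\dots,x_N$ be independent, each equal to $w\in\cW_N$ with probability $\nu(\{w\})/N$, and empty otherwise. The resulting configuration converges to $\omega$ in total variation, and its number of points is bounded in $L^2$. Comparing $f(x)$ with its value when $x_i$ is made empty shows that $\sum_i\bE\Var_if$ is at most the expected number of pivotal paths. This converges to $\mathrm{I}$, so it is eventually at most $K+1$. Since $\Var f=\bE\sum_{J\neq\emptyset}f^{=J}(x)^2$, Theorem \ref{bourgain} gives constants $k$ and $C$, depending only on $K$ and $\varepsilon$, such that
\[\Var f(x)\leq\varepsilon+4^kC\,\bE\max_{|J|\leq k}\left(\bE(f\mid x_J)-\bE f\right)^2.\]
The total variation convergence remains true when at most $k$ coordinates are omitted. Hence $\bE(f\mid x_J)-\bE f-\beta(x_J)\to0$, uniformly in $x$ and $|J|\leq k$. Letting $N\to\infty$ completes the proof.
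\end{proof}

\end{document}
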